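\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\HH}{\mathbf H}
\newcommand{\TT}{\mathbf T}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Length spectrum and volume in higher rank]
{The length spectrum and the volume of locally symmetric spaces of higher rank}
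\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the length spectrum determines the volume of closed irreducible congruence quotients of a symmetric space of higher rank whose fundamental rank is at most one. This includes all Hermitian symmetric spaces of higher rank. For a class of quaternionic quotients of a product of hyperbolic planes, we show that it also determines the Laplace spectrum on forms of every degree, which extends Huber's theorem. No transcendence conjecture is assumed. The proof recognizes most isolated closed geodesics from their lengths alone, and recovers the volume from the $p$-adic distribution of their eigenvalues.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper is about the geometric information carried by the lengths of closed geodesics. We begin with the classical case. Let $M=\Gamma\backslash X$ be a closed locally symmetric manifold of noncompact type. For $\gamma\in\Gamma$, let $\ell(\gamma)$ be the length of the closed geodesics in the corresponding free homotopy class. The \emph{length spectrum} of $M$ is the function
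\[
m_M(\ell):=\#\{\text{conjugacy classes $[\gamma]$ of $\Gamma$ with }\ell(\gamma)=\ell\}\qquad(\ell>0).
\]
For hyperbolic surfaces, Huber \cite{Hu} showed:
\begin{enumerate}
\item $m_M$ determines the volume of $M$.
\item $m_M$ determines the spectrum of the Laplacian of $M$.
\end{enumerate}
Kelmer \cite{Ke2} extended both statements to real hyperbolic manifolds of any dimension. The multiplicities are essential, since the set of lengths does not determine the volume (Leininger, McReynolds, Neumann and Reid \cite{LMNR}).

In higher rank there are two obstacles. First, closed geodesics usually come in continuous families. The trace formula (see Duistermaat, Kolk and Varadarajan \cite{DKV}) weights each family by its volume, and $m_M$ does not record these weights. Second, $\ell(\gamma)^2$ is a sum of squares of logarithms of algebraic numbers, and it is not known when two such sums can be equal. For this reason the higher rank theorems of Prasad and Rapinchuk \cite{PR} on length-commensurable spaces assume Schanuel's conjecture. As far as we know, neither (1) nor (2) has been proved for irreducible manifolds of higher rank.

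To state our results, let $X$ be a symmetric space of noncompact type and rank at least two, with the metric given by the Killing form. Let $G$ be the identity component of its isometry group. The \emph{fundamental rank} $\delta(X)$ is the absolute rank of $G$ minus that of a maximal compact subgroup. We assume throughout that
\[
\delta(X)\le 1.
\]
This holds for all Hermitian symmetric spaces, for the spaces of $\mathrm{SO}(p,q)$, $\mathrm{Sp}(p,q)$ and $\mathrm{SL}(3,\R)$, and for those of the real forms of $G_2$, $F_4$, $E_7$ and $E_8$.

Let $\Gamma\subset G$ be a torsion-free cocompact irreducible lattice. It is arithmetic, and comes from a simply connected $\Q$-group $\HH$ (see \S\ref{ss:arith}). Let $\Lambda$ be the preimage of $\Gamma$ in $\HH(\Q)$, and let $K$ be the closure of $\Lambda$ in $\HH(\A_f)$.

\begin{definition}[Congruence defect]
We put $c(\Gamma):=[\HH(\Q)\cap K:\Lambda]$, and we call $\Gamma$ a \emph{congruence lattice} if $c(\Gamma)=1$.
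\end{definition}

\begin{theorem}[Theorem \ref{th:vol}]\label{th:A}
Let $\Gamma,\Gamma'\subset G$ be torsion-free cocompact irreducible lattices. If $M=\Gamma\backslash X$ and $M'=\Gamma'\backslash X$ have the same length spectrum, then
\[
\frac{\vol(M)}{c(\Gamma)}=\frac{\vol(M')}{c(\Gamma')}.
\]
In particular, if $\Gamma$ and $\Gamma'$ are congruence lattices, then $M$ and $M'$ have the same volume, and hence the same Euler characteristic.
\end{theorem}

The lattices are not assumed to be commensurable. The defect is $1$ whenever the congruence kernel of $\HH$ is trivial. By Kneser's theorem \cite{Kn}, this is so for every lattice in $\mathrm{SO}_0(p,q)$ with $p,q\ge2$ and $p+q\ge 9$ odd, for example.

For the product $\bH^d$ of $d\ge2$ hyperbolic planes we also obtain an analogue of (2). Let $B$ be a quaternion division algebra over a totally real field $F$ of degree $d$, split at all real places. Then $B$ is ramified at two or more primes. Let $B^1$ be its group of elements of reduced norm one.

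\begin{definition}[Admissible lattices]\label{def:adm}
A torsion-free lattice $\Gamma\subset \mathrm{PSL}(2,\R)^d$ is \emph{admissible} if, for some such $B$, it lies in $B^1/\{\pm1\}$ and contains the image of a principal congruence subgroup of a maximal order whose level is prime to at least one ramified prime.
\end{definition}

\begin{theorem}[Theorem \ref{th:huber}]\label{th:B}
Two quotients of $\bH^d$ by admissible lattices with the same length spectrum have the same Laplace spectrum on $p$-forms for every $p$.
\end{theorem}

We do not treat the case $\delta(X)\ge2$, and we prove (2) only in the setting of Theorem \ref{th:B}.

The proofs use only the elements whose centralizer is a torus of split rank one. Such elements exist because $\delta(X)\le1$. Their centralizers in $\Gamma$ are cyclic, so the first obstacle does not arise for them. We count them in congruence classes (Theorem \ref{th:pgt}). We then show that, apart from a negligible set, the length of such an element determines its eigenvalues (Proposition \ref{prop:rigid}). Here a counting theorem for algebraic points takes the place of Schanuel's conjecture. It follows that eigenvalues have the same distribution on the compact groups $K$ and $K'$ (Theorem \ref{th:compare}). Finally, a $p$-adic Gauss integral extracts the Haar measure of $K$ from this distribution.

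\section{The prime geodesic theorem for isolated elements}

\subsection{Arithmetic groups}\label{ss:arith}
Fix $\Qb\subset\C$. By the arithmeticity theorem \cite[Chapter IX]{Ma}, there is a $\Q$-group $\HH$ with the following properties. It is the restriction of scalars of a simply connected absolutely almost simple group over a number field. The connected Lie group $H:=\HH(\R)$ maps onto $G$ with compact kernel. The lattice $\Gamma$ is commensurable with the image of $\HH(\Z)$.

By \cite{Bo}, we may regard $\Gamma$ as a subgroup of $\HH^{\rm ad}(\Q)$. Let $Z$ be the group of $\Q$-points of the centre of $\HH$. Then $\Gamma^1:=\Lambda/Z$ is a normal subgroup of finite index in $\Gamma$, and we put
\[
\iota:=[\Gamma:\Gamma^1].
\]
By strong approximation, $K$ is open in $\HH(\A_f)$. All elements of $\Gamma$ are semisimple. If $\gamma$ lies in a maximal torus with absolute root system $\Phi$, then
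\begin{equation}\label{eq:length}
\ell(\gamma)^2=\sum_{\alpha\in\Phi}\bigl(\log|\alpha(\gamma)|\bigr)^2 .
\end{equation}
We use this formula for all semisimple elements of $H$. The system $\Phi$ is a sum of copies of one irreducible root system, whose type is determined by $G$. Its Weyl group is denoted by $W$.

\begin{definition}[Isolated elements]
An element of $H$ is \emph{isolated} if it is regular semisimple and its centralizer, which is a maximal torus, has $\R$-split rank one.
\end{definition}

The split ranks of the Cartan subgroups of $H$ take every value between $\delta(X)$ and the rank of $X$, so isolated elements exist. The centralizer of one has the form $T=T_c\times A$, with $T_c$ compact and $A\cong\R$. We give $T$ the product of the probability measure on $T_c$ and the length measure on $A$.

\subsection{Test functions}
Fix a nonzero smooth function $u\ge0$ supported in $[-1,1]$. Fix also a smooth function $b\colon\C^\times\to[0,1]$ which vanishes near $1$ and equals $1$ outside a sufficiently small neighbourhood of $1$. For large $R$, put
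\[
\omega_R(h):=u(\ell(h)-R)\prod_{\alpha\in\Phi}b(\alpha(h))
\]
if $h\in H$ is isolated, and $\omega_R(h):=0$ otherwise.

Let $T$ run over the finitely many conjugacy classes of Cartan subgroups of split rank one. Put $W_T:=N_H(T)/T$ and
\[
I(R):=\sum_T\frac1{|W_T|}\int_T\omega_R(t)\prod_{\alpha\in\Phi}|1-\alpha(t)|\,dt .
\]
The product in the integrand is $O(e^{\kappa_T\ell(t)})$ for a constant $\kappa_T>0$, and it has this exact order on the support of $\omega_R$. Hence $I(R)\asymp e^{\kappa R}$, where $\kappa:=\max_T\kappa_T$. Note that $I(R)$ depends on $H$ but not on $\Lambda$.

Choose smooth compactly supported functions $\beta_T\ge0$ on $H/T$ with integral $1$, and define
\[
f_R(h):=\sum_T\frac1{|W_T|}\sum_{\substack{(x,t)\in H/T\times T\\ xtx^{-1}=h}}\beta_T(x)\,\omega_R(t).
\]
These functions are uniformly bounded, and the orbital integral of $f_R$ at an isolated element $h$ is $\omega_R(h)$. By Weyl's integration formula, $\int_Hf_R=I(R)$.

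Let $U_\eta$ be the $\eta$-ball about $1$ in $H$. We need a closing lemma of a standard kind (compare \cite{MMO}).

\begin{lemma}\label{lem:closing}
Let $\eta$ be small and $R$ large. Let $t\in T$ lie in the support of $\omega_R$, and let $u_1,u_2\in U_\eta$. Then $u_1tu_2=y\,ts\,y^{-1}$ with $y\in U_{C\eta}$ and $s\in T\cap U_{C\eta}$, where $C$ is independent of $t$, $R$ and $\eta$.
\end{lemma}

\begin{proof}
Let $L$ be the centralizer of $A$. Let $P^\pm=LN^\pm$ be the opposite parabolic subgroups such that conjugation by $t$ expands $N^+$ and contracts $N^-$. We call an element small if it is within $O(\eta)$ of $1$.

The element $t^{\pm1}$ strongly contracts a fixed neighbourhood of the base point of $H/P^\pm$. So $u_1tu_2$ has a fixed point in each of $H/P^\pm$ within $O(\eta)$ of the base point. Since $H/L$ is open in $H/P^+\times H/P^-$, conjugation by a small element turns $u_1tu_2$ into an element $v_1tv_2\in L$ with $v_1,v_2$ small.

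Decompose $v_1=n_1^-l_1n_1^+$ and $(t^{-1}n_1^+t)v_2=n_2^-l_2n_2^+$ in $N^-LN^+$. All the factors are small, and
\[
v_1tv_2=n_1^-\cdot(l_1t)n_2^-(l_1t)^{-1}\cdot l_1tl_2\cdot n_2^+ .
\]
By uniqueness of the decomposition, $v_1tv_2=l_1tl_2$. Now $A$ is central in $L$. Because of the factor $b$, the $T_c$-component of $t$ stays in a compact set of regular elements of $L$. The implicit function theorem in $L$ finishes the proof.
\end{proof}

Let $S_R$ be the support of $f_R$, and let $S_{R,\ell}$ be the set of its elements of length $\ell$. Lemma \ref{lem:closing} and Weyl's integration formula give, for small $\eta$ and $u_1,u_2\in U_\eta$,
\begin{gather}
|f_R(u_1hu_2)-f_R(h)|\ll\eta,\label{eq:lip}\\
\vol(U_\eta S_RU_\eta)\ll e^{\kappa R},\qquad
\vol(U_\eta S_{R,\ell}U_\eta)\ll\eta\, e^{\kappa R}.\label{eq:thick}
\end{gather}

\subsection{Prime geodesic theorem}
For a bounded class function $\theta$ on $\Lambda$, put
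\begin{equation}\label{eq:N}
N_\Lambda(R;\theta):=\sum_{[\lambda]}\vol(\Lambda_\lambda\backslash H_\lambda)\,\omega_R(\lambda)\,\theta(\lambda)
=\int_{\Lambda\backslash H}\sum_{\lambda\in\Lambda}\theta(\lambda)f_R(g^{-1}\lambda g)\,dg .
\end{equation}
Here $[\lambda]$ runs over the conjugacy classes of $\Lambda$, and subscripts denote centralizers.

Prime geodesic theorems for singular directions were proved by Deitmar \cite{De} and, for products of hyperbolic planes, by Kelmer \cite{Ke1}. We derive the version that we need by Margulis' mixing method, in the form given by Eskin and McMullen \cite{EM}.

\begin{theorem}[Prime geodesic theorem]\label{th:pgt}
\leavevmode
\begin{enumerate}
\item If $\theta$ factors through a finite quotient of $\Lambda$ and has mean value $\langle\theta\rangle$ there, then
\[
N_\Lambda(R;\theta)=\langle\theta\rangle\, I(R)+o(e^{\kappa R})\qquad(R\to\infty).
\]
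\item There is $a>0$ such that the classes of any one length $\ell$ contribute $O(e^{(\kappa-a)R})$ to $N_\Lambda(R;1)$, uniformly in $\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Lambda_1\subset\HH(\Q)$ be commensurable with $\Lambda$, and let $\pi$ be the representation of $H$ on $L^2(\Lambda_1\backslash H)$. Take a smooth bump function $\phi\ge0$ of integral $1$ supported in $U_\eta$, and put $\phi_g(y):=\sum_{\lambda\in\Lambda_1}\phi(g^{-1}\lambda y)$. Unfolding gives
\begin{equation}\label{eq:unfold}
\iint\phi(u_1)\phi(u_2)\sum_{\lambda\in\Lambda_1}f(u_1^{-1}g^{-1}\lambda g'u_2)\,du_1du_2
=\int_Hf(h)\langle\pi(h)\phi_{g'},\phi_g\rangle\,dh
\end{equation}
for bounded measurable $f$ of compact support. Below, $g$ and $g'$ stay in a fixed compact set.

(1) Let $\Lambda_1$ be the kernel of the map onto the finite quotient. By strong approximation, each noncompact simple factor of $H$ acts ergodically on $\Lambda_1\backslash H$. By the Howe--Moore theorem, the matrix coefficient in \eqref{eq:unfold} tends to $1/\vol(\Lambda_1\backslash H)$ as $h\to\infty$, uniformly in $g$ and $g'$.

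By \eqref{eq:thick} and packing with balls of a fixed radius, only $O(e^{\kappa R})$ elements $g^{-1}\lambda g'$ lie in $U_\eta S_RU_\eta$. So by \eqref{eq:lip}, the averaging in \eqref{eq:unfold} changes the sum for $f=f_R$ by $O(\eta e^{\kappa R})$. Letting first $R\to\infty$ and then $\eta\to0$, we get
\[
\sum_{\lambda\in\Lambda_1}f_R(g^{-1}\lambda g')=\frac{I(R)}{\vol(\Lambda_1\backslash H)}+o(e^{\kappa R}).
\]
Take $g'=\lambda_0g$, multiply by $\theta(\lambda_0)$, sum over $\lambda_0\in\Lambda_1\backslash\Lambda$, and integrate over $\Lambda\backslash H$.

(2) Let $\Lambda_1$ be the congruence group $\HH(\Q)\cap K$, which contains $\Lambda$. By Clozel's theorem \cite{Cl}, each noncompact simple factor of $H$ has a spectral gap on the orthogonal complement of the constants. Therefore matrix coefficients of smooth vectors in this complement decay exponentially, with constants controlled by Sobolev norms \cite[\S3]{KM}. This gives $a_1,a_2>0$ such that
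\[
\langle\pi(h)\phi_g,\phi_g\rangle\ll1+\eta^{-a_1}e^{-a_2R}\qquad(h\in U_\eta S_RU_\eta).
\]
Take $\eta=e^{-a_2R/a_1}$, and apply \eqref{eq:unfold} to the characteristic function of $U_\eta S_{R,\ell}U_\eta$. By \eqref{eq:thick}, the number of $\lambda\in\Lambda_1$ with $g^{-1}\lambda g\in S_{R,\ell}$ is $O(\eta e^{\kappa R})$. Now use \eqref{eq:N}.
\end{proof}

\subsection{Generic elements}
Let $k$ be a finite Galois extension of $\Q$ which splits $\HH$. If $\lambda\in\Lambda$ is regular with centralizer $\TT$, then $\Gal(\Qb/k)$ acts on the character group $X^*(\TT)$ through a subgroup of $W$. Following Prasad and Rapinchuk, we call $\lambda$ \emph{generic} (over $k$) if this subgroup is $W$. The sieve in the next proof is that of Jouve, Kowalski and Zywina \cite{JKZ}.

\begin{lemma}\label{lem:generic}
The non-generic classes contribute $o(e^{\kappa R})$ to $N_\Lambda(R;1)$.
\end{lemma}

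\begin{proof}
Let $p_1,\dots,p_r$ be large primes which split completely in $k$. By strong approximation, $\Lambda$ maps onto $\prod_i\HH(\mathbb F_{p_i})$. The conjugacy classes of maximal tori of $\HH$ over $\mathbb F_{p_i}$ correspond to the conjugacy classes of $W$. For each class of $W$, the regular elements lying in tori of that type form a proportion at least $c$ of $\HH(\mathbb F_{p_i})$, where $c>0$ depends only on $W$ (see \cite{JKZ}). If $\lambda$ reduces to such an element, then a Frobenius element at $p_i$ acts on $X^*(\TT)$ by an element of that class.

No proper subgroup of a finite group meets every conjugacy class. Hence the non-generic elements map into a conjugation invariant subset of $\prod_i\HH(\mathbb F_{p_i})$ of density at most $|W|(1-c)^r$. Apply Theorem \ref{th:pgt}(1) and let $r\to\infty$.
\end{proof}

\section{Closed geodesics of equal length}

From now on $\Gamma'$ is a second torsion-free cocompact irreducible lattice in $G$. The objects attached to it carry a prime, and we use the same functions $u$ and $b$ for both lattices. By symmetry we may assume that
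\begin{equation}\label{eq:rank}
\text{the absolute rank of $\HH'$ is at most that of $\HH$.}
\end{equation}

\subsection{Exceptional lengths}
Let $\lambda$ be an isolated element of $\Lambda$ or $\Lambda'$ of positive length, with centralizer $\TT$. Write $\chi\mapsto\bar\chi$ for the action of complex conjugation on $X^*(\TT)$. The characters $\alpha+\bar\alpha$ span a line, and $(\alpha+\bar\alpha)(\lambda)=|\alpha(\lambda)|^2$. So \eqref{eq:length} gives
\begin{equation}\label{eq:tau}
\ell(\lambda)^2=q\,(\log\tau)^2,\qquad \tau=\tau(\lambda):=\max_\alpha|\alpha(\lambda)|^2,
\end{equation}
where $q$ belongs to a fixed finite set of positive rational numbers.

\begin{definition}[Exceptional lengths]
A number $\ell>0$ is \emph{exceptional} if there are an isolated $\lambda\in\Lambda\cup\Lambda'$, an element $\delta\in\Gamma\cup\Gamma'$ and an eigenvalue $z$ of $\Ad\delta$ such that
\[
\ell(\lambda)=\ell(\delta)=\ell\quad\text{and}\quad\log|z|\notin\Q\log\tau(\lambda).
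\]
\end{definition}

We cannot show that there are no exceptional lengths, but we can show that they are rare. We combine the following two theorems, in the manner introduced by Pila and Zannier \cite{PZ}.

\smallskip
$\bullet$ (Pila \cite{Pi}, extending Pila--Wilkie \cite{PW}.) Let $\mathcal Z\subset\R^n$ be definable in the real exponential field, which is o-minimal \cite{Wi}. Let $\mathcal Z^{\rm alg}$ be the union of its connected semialgebraic subsets of positive dimension. For fixed $D$ and $\ve>0$, the set $\mathcal Z\setminus\mathcal Z^{\rm alg}$ has $O(Y^\ve)$ points whose coordinates are algebraic of degree at most $D$ and multiplicative height at most $Y$.

$\bullet$ (Ax \cite{Ax}.) If $v_1,\dots,v_s$ are analytic functions on an interval which are $\Q$-linearly independent modulo constants, then $\C(v_1,\dots,v_s,e^{v_1},\dots,e^{v_s})$ has transcendence degree at least $s+1$ over $\C$.

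\begin{proposition}\label{prop:exc}
For every $\ve>0$, there are $O(e^{\ve R})$ exceptional lengths $\ell\le R$.
\end{proposition}

\begin{proof}
Let $\lambda$ and $\delta$ be as in the definition. Let $a_1,\dots,a_n$ be the squared absolute values of the eigenvalues of $\Ad\delta$. By \eqref{eq:length} and \eqref{eq:tau}, the point $(\tau,a_1,\dots,a_n)$ lies in
\[
\mathcal Z:=\Bigl\{(x_0,\dots,x_n)\in\R_{>0}^{n+1}\ \Big|\ x_0>1,\ 4q(\log x_0)^2=\sum_{i=1}^n(\log x_i)^2\Bigr\}.
\]
Its coordinates are algebraic integers of bounded degree. Each of their conjugates is a product of two eigenvalues of $\Ad\lambda$ or of $\Ad\delta$, so it has absolute value at most $e^{2R}$. There are finitely many choices of $(q,n)$, and $(q,\tau)$ determines $\ell$. By Pila's theorem it suffices to show that $\log x_i\in\Q\log x_0$ for all $i$ at every point of $\mathcal Z^{\rm alg}$.

Such a point is an endpoint of a nonconstant analytic arc in $\mathcal Z$ whose coordinates are algebraic functions. Among the functions $\log x_i$ on this arc, choose a basis $v=(v_1,\dots,v_s)$ of their $\Q$-span modulo constants. Then $(\log x_i)_i=w+Ev$, where $w$ is a constant real vector and $E\ne0$ is a rational matrix. The functions $e^{v_j}$ are algebraic, so by Ax's theorem the $v_j$ are algebraically independent.

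It follows that the quadratic form $4qy_0^2-\sum_{i\ge1} y_i^2$ vanishes on the real span of $w$ and the image of $E$. This form has signature $(1,n)$, so the span is a line. The line is rational because it is the image of $E$. It contains $(\log x_i)_i$ along the arc, and therefore at its endpoint.
\end{proof}

\subsection{Reflections of root systems}

\begin{lemma}\label{lem:root}
Let $\Phi$ be an orthogonal sum of isometric copies of an irreducible reduced root system. Suppose that $v\in\Q\Phi$ has the length of some root, and that the reflection $s_v$ preserves $\Phi$. Then $v\in\Phi$.
\end{lemma}

\begin{proof}
The ratio of the squared lengths of two roots is $1$, $2^{\pm1}$ or $3^{\pm1}$. So if $v$ is a rational multiple of a root, then it is a root.

Otherwise the mirror of $s_v$ meets an open Weyl chamber, and $s_v$ permutes the corresponding simple roots. Being a reflection, it exchanges two of them, say $\alpha$ and $\beta$, and fixes the others. Either one component has a nontrivial diagram automorphism, or two components of rank one are exchanged. In both cases all roots have the same length. Now $v\in\Q(\alpha-\beta)$, and $|\alpha-\beta|^2/|\alpha|^2$ is $2$ or $3$. This contradicts $|v|=|\alpha|$.
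\end{proof}

\subsection{Recovering an element from its length}
We now fix the field $k$. A maximal $\Q$-torus of $\HH^{\rm ad}$ or $\HH'^{\rm ad}$ splits over a field of bounded degree, so its rational torsion points have bounded order. Hence there is an integer $m\ge1$ which kills all lifts of these points to $\HH(\Qb)$ or $\HH'(\Qb)$. We take $k$ so large that:
\begin{enumerate}
\item $k$ splits $\HH$ and $\HH'$, and contains the $m$-th roots of unity;
\item every element of $\Gamma$ lifts to $\HH(k)$, and every element of $\Gamma'$ lifts to $\HH'(k)$.
\end{enumerate}
The second condition can be met because the lattices are finitely generated.

\begin{definition}[Related elements and good lengths]
Two regular elements of $\Lambda\cup\Lambda'$ are \emph{related} if some $\Q$-isomorphism between their centralizers identifies the two root systems and carries one element to the other. A number $\ell>0$ is \emph{good for $\Lambda$} if it is not exceptional and is the length of a generic isolated element of $\Lambda$.
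\end{definition}

Related elements have the same length and the same value of $\omega_R$. If one of them is isolated or generic, so is the other. The first part of the next proof follows the isogeny theorem of Prasad and Rapinchuk \cite[\S4]{PR}.

\begin{proposition}\label{prop:rigid}
Let $\lambda\in\Lambda$ be generic and isolated, of good length $\ell$. Let $\delta$ be an element of $\Gamma$ or $\Gamma'$ of length $\ell$. Then $\delta$ has a lift to $\Lambda$ or $\Lambda'$, respectively, which is related to $\lambda$. The centralizer of $\delta$ in the adjoint group is a torus, and its centralizer in the lattice is infinite cyclic.
\end{proposition}

\begin{proof}
We write the proof for $\delta\in\Gamma'$. For $\delta\in\Gamma$, delete the primes from the groups. Let $\TT$ be the centralizer of $\lambda$, and let $\TT'\subset\HH'$ be a maximal $\Q$-torus whose adjoint image contains $\delta$. Let $\Phi$ and $\Phi'$ be their root systems. Put $V:=X^*(\TT)\otimes\Q$ and $V':=X^*(\TT')\otimes\Q$, with the inner products dual to the Killing forms. Evaluation of roots defines $\Gal(\Qb/\Q)$-equivariant linear maps
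\[
e\colon V\to\Qb^\times\otimes\Q,\quad\alpha\mapsto\alpha(\lambda),\qquad
e'\colon V'\to\Qb^\times\otimes\Q,\quad\beta\mapsto\beta(\delta).
\]

$\bullet$ Galois modules: Under $W$, the space $V\otimes\C$ is a sum of pairwise inequivalent irreducible representations, one for each component of $\Phi$. The Galois group permutes these transitively, and its image contains $W$. So $V$ is an absolutely irreducible Galois module. Since $\ell>0$, the map $e$ is nonzero and hence injective. Its image is generated, as a Galois module, by $\tau=\tau(\lambda)$.

Choose $\beta\in\Phi'$ with $|\beta(\delta)|\ne1$. As $\ell$ is not exceptional, $e'(\beta+\bar\beta)$ is a nonzero rational power of $\tau$. Thus $e'(V')\supset e(V)$. By \eqref{eq:rank}, $e'$ is injective with image $e(V)$, and $\varphi:=e'^{-1}e\colon V\to V'$ is an isomorphism of Galois modules.

$\bullet$ Root systems: Both inner products are Galois invariant, so by absolute irreducibility $\varphi$ is a similarity. It matches the linear forms $\log|e(\cdot)|$ and $\log|e'(\cdot)|$. By \eqref{eq:length}, both forms have norm $\ell$. Hence $\varphi$ is an isometry.

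For $\alpha\in\Phi$, the reflection $s_\alpha$ is induced by a Galois automorphism. The same automorphism induces $s_{\varphi(\alpha)}$ on $V'$, so this reflection preserves $\Phi'$. The components of $\Phi$ and $\Phi'$ have the same type, and so the same root lengths. Lemma \ref{lem:root} gives $\varphi(\Phi)\subset\Phi'$. The two systems have the same rank, so equality holds.

Thus $\varphi$ identifies the weight lattices. Since the groups are simply connected, it defines a $\Q$-isomorphism $\TT\cong\TT'$ which identifies the root systems. Let $\lambda'\in\TT'(\Q)$ be the image of $\lambda$.

$\bullet$ Torsion: For every $\beta\in\Phi'$, the ratio $\beta(\delta)/\beta(\lambda')$ is a root of unity. Let $\tilde\delta\in\TT'(k)$ be a lift of $\delta$, and put $\zeta:=\tilde\delta\lambda'^{-1}$. Then $\zeta^m=1$, so $\chi(\zeta)\in k$ for all $\chi\in X^*(\TT')$. Since $\zeta\in\TT'(k)$ and $\Gal(\Qb/k)$ acts through the full Weyl group, we get $(w\chi)(\zeta)=\chi(\zeta)$ for every element $w$ of that group. Take for $w$ a simple reflection $s_\beta$, and for $\chi$ the corresponding fundamental weight. This gives $\beta(\zeta)=1$. So $\zeta$ is central, and $\lambda'$ is a lift of $\delta$. It lies in $\Lambda'$ by the definition of that group.

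$\bullet$ Centralizers: As $e'$ is injective, no root is trivial on $\delta$, and no nontrivial element of the Weyl group fixes $\delta$. So the centralizer of $\delta$ in $\HH'^{\rm ad}$ is the image of $\TT'$. This torus has $\R$-split rank one, and $\Gamma'$ is discrete and torsion-free. The last assertion follows.
\end{proof}

\section{The length spectrum and the volume}

In this section we assume that $m_M=m_{M'}$.

\subsection{Comparison of the two prime geodesic theorems}
Let $\theta$ and $\theta'$ be locally constant class functions on $K$ and $K'$. We call them \emph{compatible} if the function which they define on the disjoint union of $\Lambda$ and $\Lambda'$ takes equal values at related elements.

\begin{theorem}\label{th:compare}
We have $H\cong H'$, $|Z|=|Z'|$ and $\iota=\iota'$, and some element of $\Lambda$ is related to an element of $\Lambda'$. If $\theta$ and $\theta'$ are compatible, then the mean of $\theta$ over $K$ equals the mean of $\theta'$ over $K'$.
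\end{theorem}

\begin{proof}
By Lemma \ref{lem:generic}, Proposition \ref{prop:exc} and Theorem \ref{th:pgt}(2), the lengths which are not good for $\Lambda$ contribute $o(e^{\kappa R})$ to $N_\Lambda(R;1)$. The same holds for $\Lambda'$. In particular, good lengths exist.

A good length for $\Lambda$ is also a length of $M'$. So Proposition \ref{prop:rigid} gives related elements $\lambda\in\Lambda$ and $\lambda'\in\Lambda'$. The isomorphism between their centralizers identifies the centres of $\HH$ and $\HH'$, whence $|Z|=|Z'|$. It also shows that equality holds in \eqref{eq:rank}. The groups $H$ and $H'$ have the same noncompact factors, and their compact factors are simply connected and of the same type. Therefore $H\cong H'$, and $I(R)$ is the same for both groups. The situation is now symmetric, so Proposition \ref{prop:rigid} shows that $\Lambda$ and $\Lambda'$ have the same good lengths.

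Fix a good length $\ell$ and a generic isolated $\lambda\in\Lambda$ of that length. Put
\[
w_M(\ell):=\sum_{[\gamma]\subset\Gamma,\ \ell(\gamma)=\ell}\ell(\gamma_0),
\]
where $\gamma_0$ generates the centralizer $\Gamma_\gamma$. We claim that $w_M(\ell)=w_{M'}(\ell)$. For $j\ge1$, an element of length $\ell/j$ has an infinite cyclic centralizer, because its $j$-th power has one. So it is a positive power of a unique primitive element. If $p_M$ counts the primitive classes, then
\[
m_M(\ell/j)=\sum_{i\ge1}p_M\bigl(\ell/(ij)\bigr),\qquad
w_M(\ell)=\sum_{j\ge1}\frac{\ell}{j}\,p_M(\ell/j).
\]
These sums are finite, and the same formulas hold for $M'$. The claim follows by M\"obius inversion.

Next we compute the contribution of $\ell$ to $N_\Lambda(R;\theta)$. By Proposition \ref{prop:rigid}, each class $[\gamma]$ of $\Gamma$ of length $\ell$ lies in $\Gamma^1$. It splits into $[\Gamma:\Gamma^1\Gamma_\gamma]$ classes of $\Gamma^1$. The centralizer of $\gamma$ in $\HH^{\rm ad}$ is a torus, so each of these has $|Z|$ pairwise non-conjugate lifts to $\Lambda$. These lifts are related to the elements $z\lambda$ with $z\in Z$. Each of them has the volume factor $[\Gamma_\gamma:\Gamma^1_\gamma]\,\ell(\gamma_0)/|Z|$ in \eqref{eq:N}. The product of the two indices is $\iota$, so the contribution is
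\[
\iota\, w_M(\ell)\,\omega_R(\lambda)\,\frac1{|Z|}\sum_{z\in Z}\theta(z\lambda).
\]
By compatibility, the contribution of $\ell$ to $N_{\Lambda'}(R;\theta')$ is the same expression with $\iota'$ in place of $\iota$. Summing over the good lengths, we obtain
\[
\iota^{-1}N_\Lambda(R;\theta)=\iota'^{-1}N_{\Lambda'}(R;\theta')+o(e^{\kappa R}).
\]
Theorem \ref{th:pgt}(1) now gives $\langle\theta\rangle/\iota=\langle\theta'\rangle/\iota'$. These are the means over $K$ and $K'$, since $\Lambda$ and $\Lambda'$ are dense there. The choice $\theta=\theta'=1$ gives $\iota=\iota'$.
\end{proof}

\subsection{Gauss integrals and the volume}
Let $\rho$ be the direct sum of the fundamental representations of $\HH$ over $\Qb$, and define $\rho'$ in the same way. After replacing both by the same multiple, we may assume that they are defined over $\Q$. They are faithful, and related elements have the same eigenvalues in them.

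The form $Q(Y,Y'):=\tr\bigl(d\rho(Y)d\rho(Y')\bigr)$ on the Lie algebra $\mathfrak h$ of $\HH$ is a nonzero rational multiple of the Killing form. The multiple is the same for $\HH'$. Let $\psi=\prod_v\psi_v$ be the standard character of $\A/\Q$. At each place $v$, give $\mathfrak h(\Q_v)$ the measure which is self-dual for $\psi_v\circ Q$, and give $\HH(\Q_v)$ the corresponding Haar measure. By the product formula, the product of these measures is the Tamagawa measure.

The Tamagawa number of a simply connected group is $1$ (Kottwitz \cite{Ko}, together with the Hasse principle \cite[Chapter 6]{PlR}). With strong approximation, this gives
\begin{equation}\label{eq:tam}
\frac{c(\Gamma)}{\vol(K)}=\vol(\Lambda\backslash H)=C_H\,\frac{\iota}{|Z|}\,\vol(M),
\end{equation}
where $C_H$ depends only on $H$ and its measure. In particular $C_H=C_{H'}$.

\begin{theorem}\label{th:vol}
We have $\vol(M)/c(\Gamma)=\vol(M')/c(\Gamma')$.
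\end{theorem}

\begin{proof}
By \eqref{eq:tam} and Theorem \ref{th:compare}, we must show that $\vol(K)=\vol(K')$. For a finite set $\Sigma$ of primes, put $\Q_\Sigma:=\prod_{p\in\Sigma}\Q_p$, and let $K_\Sigma$ be the projection of $K$ to $\HH(\Q_\Sigma)$. Then $\vol(K_\Sigma)\to\vol(K)$ as $\Sigma$ exhausts the primes. So it is enough to compare $K_\Sigma$ with $K'_\Sigma$.

Let $\mathcal U$ be the set of $g\in\HH(\Q_\Sigma)$ such that, for each $p\in\Sigma$, all eigenvalues $z$ of $\rho(g_p)$ satisfy $|z-1|_p\le p^{-2}$. This set is open and closed. The logarithm maps it bijectively onto an open subset of $\mathfrak h(\Q_\Sigma)$. It preserves the measures, because the Jacobian $\det\bigl((1-e^{-\operatorname{ad}Y})/\operatorname{ad}Y\bigr)$ of the exponential is a unit there.

For $\xi\in\Q_\Sigma^\times$ and $g\in K_\Sigma$, put
\[
\theta_\xi(g):=
\begin{cases}
\psi\bigl(\tfrac12\,\xi\,Q(\log g,\log g)\bigr)&\text{if }g\in\mathcal U,\\
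0&\text{otherwise.}
\end{cases}
\]
We regard $\theta_\xi$ as a locally constant class function on $K$, and define $\theta'_\xi$ on $K'$ likewise. The number $Q(\log g_p,\log g_p)$ is the sum of $(\log z)^2$ over the eigenvalues $z$ of $\rho(g_p)$. Hence $\theta_\xi$ and $\theta'_\xi$ are compatible.

Let $\phi$ be the characteristic function of the compact open set $\log(K_\Sigma\cap\mathcal U)$, and let $n:=\dim\HH=\dim\HH'$. Weil's formula for the Fourier transform of a quadratic character \cite[Th\'eor\`eme 2]{We} gives
\begin{align*}
\vol(K_\Sigma)\,|\langle\theta_\xi\rangle|
&=\Bigl|\int\phi(Y)\,\psi\bigl(\tfrac12\xi\, Q(Y,Y)\bigr)\,dY\Bigr|\\
&=|\xi|_\Sigma^{-n/2}\Bigl|\int\hat\phi(Y)\,\psi\bigl(-\tfrac12\xi^{-1}Q(Y,Y)\bigr)\,dY\Bigr|.
\end{align*}
The function $\hat\phi$ has compact support. If all $|\xi_p|_p$ are large, the last integral therefore equals $\int\hat\phi=\phi(0)=1$. For such $\xi$,
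\[
\vol(K_\Sigma)^{-1}=|\xi|_\Sigma^{n/2}\,|\langle\theta_\xi\rangle| ,
\]
and likewise for $K'_\Sigma$. By Theorem \ref{th:compare}, the two right hand sides are equal.
\end{proof}

\section{Huber's theorem for products of hyperbolic planes}

Let $X=\bH^d$, and let $\Gamma=\Lambda/\{\pm1\}$ be admissible in the sense of Definition \ref{def:adm}. Then $\HH$ is the restriction of scalars of $B^1$, and $H=\mathrm{SL}(2,\R)^d$. There is a ramified prime $v_0$ such that $K$ contains $B^1_{v_0}$, necessarily as a direct factor.

\subsection{The sum over elements of a given trace}
Let $\Sigma$ be the set of places of $F$ above a finite set of rational primes. We take it so large that $K=K_\Sigma\times\prod_{v\notin\Sigma}\mathrm{SL}(2,\mathcal O_v)$. Give each $F_v$ its standard self-dual measure.

The reduced trace is a submersion on $B_v^1\setminus\{\pm1\}$. So the image of the Haar probability measure of $K_\Sigma$ under $\Trd$ has a density $p_K$ on $\prod_{v\in\Sigma}F_v$. This density is locally constant on the set where $t_v\ne\pm2$ for all $v$. Let $p_v$ be the analogous density for $\mathrm{SL}(2,\mathcal O_v)$. For $\phi\in C_c^\infty(H)$, let $\phi^\flat$ be the density of the image of $\phi(h)\,dh$ under the trace map $H\to\R^d=F\otimes\R$.

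The following is a form of Siegel's mass formula. Its proof is the stabilization of the elliptic terms due to Labesse and Langlands \cite{LL}.

\begin{proposition}\label{prop:siegel}
For $t\in\mathcal O_F\setminus\{\pm2\}$ we have
\[
\int_{\Lambda\backslash H}\ \sum_{\lambda\in\Lambda,\ \Trd\lambda=t}\phi(g^{-1}\lambda g)\,dg=C(t)\,\phi^\flat(t)\,p_K(t),
\]
where $C(t)$ depends only on $F$, $\Sigma$ and $t$, and is invariant under $\Aut(F)$.
\end{proposition}

\begin{proof}
If $t^2-4$ is a square in $F$, the sum is empty and we put $C(t):=0$. Otherwise let $L:=F(\sqrt{t^2-4})$, with quadratic character $\chi$ and norm one torus $L^1$. Let $\mathcal X\subset B^1$ be the $F$-variety defined by $\Trd=t$. If $\mathcal X(F)$ is empty, then $L_v$ is split at some prime $v$ ramified in $B$. In that case $p_K(t)=0$ and both sides vanish.

Suppose then that $x_0\in\mathcal X(F)$. Its centralizer in $B^1$ is $L^1$, and $\mathcal X\cong L^1\backslash B^1$. Give $\mathcal X(F_v)$ the quotient of the measure on $B_v^1$ by $dt$. Form Tamagawa measures, using at the finite places the convergence factors $L_v(1,\chi)$ for $L^1$ and $L_v(1,\chi)^{-1}$ for $\mathcal X$. Let $\tau_L$ be the volume of $L^1(F)\backslash L^1(\A_F)$.

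Put $\Psi:=\phi\otimes1_K$. By strong approximation and unfolding, $\vol(K)$ times the left hand side equals
\begin{equation}\label{eq:orbits}
\int_{B^1(F)\backslash B^1(\A_F)}\sum_{x\in\mathcal X(F)}\Psi(g^{-1}xg)\,dg
=\tau_L\sum_{[x]}\int_{B^1(\A_F)\cdot x}\Psi ,
\end{equation}
where $[x]$ runs over the $B^1(F)$-orbits in $\mathcal X(F)$.

Every point of $\mathcal X(\A_F)$ is $g^{-1}x_0g$ with $g\in B^\times(\A_F)$. Its $B^1(\A_F)$-orbit is classified by $\Nrd g$ modulo norms from $\A_L^\times$. Since $B$ is totally indefinite, the rational orbits are classified in the same way by $F^\times/N(L^\times)$. By Hasse's norm theorem and the reciprocity law, the rational orbits correspond bijectively to the adelic orbits on which the function
\[
\epsilon(g^{-1}x_0g):=\chi(\Nrd g)
\]
equals $1$. So \eqref{eq:orbits} is $\frac12\tau_L\int_{\mathcal X(\A_F)}(1+\epsilon)\Psi$.

The algebra $L_{v_0}$ is a field, so there is $g\in B_{v_0}^\times$ with $\chi_{v_0}(\Nrd g)=-1$. Conjugation by $g$ preserves $\Psi$ and the measure, and it changes the sign of $\epsilon$. Hence $\int\epsilon\Psi=0$. Factoring $\int\Psi$ over the places and dividing by $\vol(K)$, we obtain the formula with
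\[
C(t)=\frac{\tau_L}2\prod_{v\in\Sigma}L_v(1,\chi)^{-1}\prod_{v\notin\Sigma,\ v<\infty}L_v(1,\chi)^{-1}p_v(t).\qedhere
\]
\end{proof}

\subsection{Comparison of the trace formulas}
Let $\widehat G=\mathrm{PGL}(2,\R)^d\rtimes S_d$ be the full isometry group of $\bH^d$.

\begin{theorem}\label{th:huber}
Let $\Gamma$ and $\Gamma'$ be admissible lattices with $m_M=m_{M'}$. Then the representations of $\widehat G$ on $L^2(\Gamma\backslash\widehat G)$ and $L^2(\Gamma'\backslash\widehat G)$ are equivalent. In particular, $M$ and $M'$ are isospectral on $p$-forms for every $p$.
\end{theorem}

\begin{proof}
The components of the root system correspond, Galois equivariantly, to the embeddings $\sigma\colon F\to\Qb$. If $\pm\varpi_\sigma$ are the halves of the roots of that component, then
\[
\sigma(\Trd\lambda)=\varpi_\sigma(\lambda)+\varpi_\sigma(\lambda)^{-1}.
\]
So for any two related elements there is an isomorphism between their ground fields which carries one trace to the other. By Theorem \ref{th:compare} we may identify $F'$ with $F$. We use the same $\Sigma$ for both lattices.

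If $r$ is a locally constant $\Aut(F)$-invariant function on $\prod_{v\in\Sigma}F_v$, then the functions $r\circ\Trd$ on $K$ and $K'$ are compatible. Theorem \ref{th:compare} and the local constancy of the densities give
\begin{equation}\label{eq:sym}
\sum_{a\in\Aut(F)}p_K(at)=\sum_{a\in\Aut(F)}p_{K'}(at)\qquad(t\in F\setminus\{\pm2\}).
\end{equation}

Let $f\in C_c^\infty(\widehat G)$. Write $\widehat G=G\rtimes\Omega$ with $\Omega\cong\{\pm1\}^d\rtimes S_d$. Let $\phi$ be the pullback to $H$ of the function $g\mapsto\sum_{s\in\Omega}f(s^{-1}gs)$ on $G$. Up to a constant factor independent of $\Gamma$, the trace of $f$ on $L^2(\Gamma\backslash\widehat G)$ is
\[
\int_{\Lambda\backslash H}\sum_{\lambda\in\Lambda}\phi(g^{-1}\lambda g)\,dg
=2\vol(\Lambda\backslash H)\,\phi(1)+\sum_{t\in\mathcal O_F\setminus\{\pm2\}}C(t)\,\phi^\flat(t)\,p_K(t).
\]
Here we used Proposition \ref{prop:siegel}, and the fact that $\pm1$ are the only elements of $B^1$ with trace $\pm2$. The sum over $t$ is finite.

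$\bullet$ Central terms: Both lattices are congruence lattices. So these terms agree for $\Gamma$ and $\Gamma'$ by Theorem \ref{th:vol}.

$\bullet$ Non-central terms: The function $\phi$ is invariant under permutations of the factors of $H$, so $\phi^\flat$ is a symmetric function on $\R^d$. Thus $C(t)\phi^\flat(t)$ is independent of the ordering of the real places, and it is invariant under $\Aut(F)$. By \eqref{eq:sym}, the sums over $t$ agree.

The two representations decompose discretely with finite multiplicities and have the same character. They are therefore equivalent. Isospectrality on $p$-forms follows, as in \cite{DG}.
\end{proof}

\end{document}
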